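\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,graphicx,fullpage}
\usepackage[linesnumbered,ruled,noend]{algorithm2e}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\Sz}{\mathsf{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\REAL}{\mathbb{R}}

\title{The Optimal Size of Coresets in the Sensitivity Framework}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $\eps$-coreset is a weighted subset of the input that reproduces the cost of every query up to a factor of $1\pm\eps$. The standard general bound, due to Braverman, Feldman, Lang, Statman and Zhou, is that $O(dt\eps^{-2}\log t)$ points suffice when the total sensitivity is $t$ and the dimension is $d$.

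We show that the optimal worst-case size is
\[
\Theta\left(\frac{dt}{\eps^2}\,\log\Big(1+\big(t^{d-1}\eps^2\big)^{\frac1{d+1}}\Big)\right)
\]
for all $t\ge2$, $d\ge1$ and $0<\eps<1$, with absolute constants. The upper bound replaces independent sampling by partial colorings. The lower bound applies to every weighted subset, and rests on a new result about random point sets in finite affine spaces. As applications we determine, up to absolute constants, the size of relative $(p,\eps)$-approximations, the size of $\eps$-approximations, and the discrepancy of set systems of VC dimension $d\ge 2$.
\end{abstract}

\section{Introduction}
Many tasks in learning and geometry ask for a query $q$ that minimizes a sum of losses $\sum_{p\in P}w(p)f(p,q)$ over a large input $P$. A coreset replaces this sum by a much shorter one that is accurate for all queries at once. Any solver can then be run on the coreset, so its size governs the cost of all later processing.

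The main general tool for building coresets is sensitivity sampling~\cite{LS10,FL11}. The sensitivity of a point is the largest share of the cost that it carries in any query, and points are drawn independently in proportion to upper bounds on these shares. The analysis has two parameters: the sum $t$ of the bounds, and the VC dimension $d$ of the level sets of the rescaled losses. Braverman, Feldman, Lang, Statman and Zhou~\cite{BFLSZ}, building on Li, Long and Srinivasan~\cite{LLS01}, showed that
\begin{equation}\label{eq:old}
O\Big(\frac{t}{\eps^2}\Big(d\log t+\log\frac1\delta\Big)\Big)
\end{equation}
samples form an $\eps$-coreset with probability $1-\delta$. In the formulation of Feldman, Schmidt and Sohler~\cite{FSS20}, this is still the general bound in use; see for example~\cite{DIKMO26}.

The bound~\eqref{eq:old} is tight for independent samples, but this does not tell us how small a coreset can be. On one side, discrepancy theory~\cite{MWW93,Mat95}, applied with additive error $\eps/t$, gives coresets of size
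\begin{equation}\label{eq:mat}
O_d\big((t/\eps)^{2d/(d+1)}\big)
\end{equation}
for fixed $d\ge2$. On the other side, lower bounds for $\eps$-nets~\cite{PW90,KPW92} give $\Omega(dt\log t)$, and geometric discrepancy~\cite{Ale90} gives the exponent $2d/(d+1)$ for $1/\eps$ when $t$ and $d$ are constant. In this paper we find the optimal dependence on the three parameters jointly.

\subsection{Our Contributions}
For $t\ge1$, an integer $d\ge1$ and $\eps\in(0,1)$, let
\begin{equation}\label{eq:S}
\rho=\big(t^{d-1}\eps^2\big)^{\frac1{d+1}},\qquad \Sz(t,d,\eps)=\frac{dt}{\eps^2}\ln(1+\rho).
\end{equation}

\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following hold.
\begin{enumerate}
\item Every query space of total sensitivity at most $t$ and dimension at most $d$ has an $\eps$-coreset of size at most $C\cdot\Sz(t,d,\eps)$. For $d\ge2$, it can be taken to be a multiset weighted exactly as in sensitivity sampling.
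\item For $t\ge2$, some such query space has no $\eps$-coreset of size less than $c\cdot\Sz(t,d,\eps)$, even if negative weights are allowed.
\end{enumerate}
\end{theorem}

Since $\rho\le t$ and $t\rho/\eps^2=(t/\eps)^{2d/(d+1)}$, our bound never exceeds~\eqref{eq:old} or~\eqref{eq:mat}. For $d,t\ge2$ there are three regimes.
\begin{itemize}
\item If $\eps\le t^{-(d-1)/2}$, the optimal size is $\Theta(d(t/\eps)^{2d/(d+1)})$. This is smaller than~\eqref{eq:old} by a factor of $(\log t)/\rho$, and it shows that the right constant in~\eqref{eq:mat} is $\Theta(d)$.
\item If $\rho\to\infty$ and $\rho=t^{o(1)}$, the optimal size is asymptotically smaller than both earlier bounds. For example, for fixed $d$ and $\rho=\log t$, both give $t\eps^{-2}\log t$, and the truth is $t\eps^{-2}\log\log t$.
\item If $\rho=t^{\Omega(1)}$, which includes all $\eps\ge t^{-(d-1)/4}$, the optimal size is $\Theta(dt\eps^{-2}\log t)$. Here no construction can improve on~\eqref{eq:old}. To our knowledge, this lower bound was known only for independent samples.
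\end{itemize}

The upper bound combines Matou\v{s}ek's chaining argument~\cite{Mat95}, in a size-sensitive form as in Ezra~\cite{Ezr16}, with the partial coloring theorem of Lovett and Meka~\cite{LM15}. We use each partial coloring to change weights, as Reis and Rothvoss~\cite{RR20} do for spectral sparsifiers. To obtain the weights of sensitivity sampling, we add one step of Spencer's entropy argument~\cite{Spe85}.

The lower bound is our main technical result. Its queries are hyperplanes over a finite field. The usual second moment argument for such designs finds a query whose error is one standard deviation, and so it misses both the factor $d$ and the logarithm. We show that on a random subset of density $1/K$, the error is about $\sqrt{\log K}$ standard deviations, as if the hyperplanes were independent random sets. The proof uses small fingerprints, an idea from the container method~\cite{KW82} that Balogh and Solymosi~\cite{BS18} applied to $\eps$-nets.

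\paragraph{Applications and Generalizations.}
Section~\ref{sec:app} derives tight bounds for three classical quantities of range spaces. Our upper bound needs only a covering condition, which also yields weighted approximations of size linear in $1/p$ for several geometric range spaces. Figure~\ref{fig:app} lists these results.

\begin{figure}[!htb]
\centering
\renewcommand{\arraystretch}{1.6}
\resizebox{\textwidth}{!}{
\begin{tabular}{|c|c|c|c|}\hline
Problem & This paper & Previous upper bounds & Reference\\\hline
$\eps$-coreset & $\Theta(\Sz(t,d,\eps))$ & \eqref{eq:old} and \eqref{eq:mat} & Thm.~\ref{thm:main}\\\hline
Relative $(p,\eps)$-approximation & $\Theta(\Sz(1/p,d,\eps))$ & the same, with $t=1/p$ \cite{LLS01,HS11,Mat95} & Thm.~\ref{thm:rel}\\\hline
$\eps$-approximation & $\Theta(d\,\eps^{-2d/(d+1)})$ & $O(d\eps^{-2})$ \cite{LLS01}, $O_d(\eps^{-2d/(d+1)})$ \cite{Mat95} & Thm.~\ref{thm:rel}\\\hline
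Discrepancy & $\Theta(\sqrt d\,n^{1/2-1/(2d)})$ & $O_d(n^{1/2-1/(2d)})$ \cite{Mat95} & Thm.~\ref{thm:disc}\\\hline
Relative approximation, halfplanes & $O(p^{-1}\eps^{-4/3})$, weighted & $O(p^{-1}\eps^{-4/3}\log^{4/3}\frac1{p\eps})$, unweighted \cite{HS11} & Thm.~\ref{thm:shallow}\\\hline
\end{tabular}}
\caption{Summary of results. Only $O_d(\cdot)$ hides a dependence on $d$.}
\label{fig:app}
\end{figure}

\subsection{Preliminaries}
Implied constants are absolute unless we say otherwise. For a measure $\nu$ and a function $g$ on a finite set, we write $\nu g=\sum_p\nu(p)g(p)$. We identify sets with their indicator functions.

\begin{definition}[Query Space and $\eps$-Coreset]
A \emph{query space} $(P,w,Q,f)$ consists of a finite set $P$, weights $w:P\to(0,\infty)$, a set $Q$ of queries, and a loss $f:P\times Q\to[0,\infty)$. Let $\cost(q)=\sum_{p\in P}w(p)f(p,q)$. A multiset $S$ of points of $P$ with weights $u\ge0$ is an \emph{$\eps$-coreset} if
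\[
\Big|\sum_{p\in S}u(p)f(p,q)-\cost(q)\Big|\le\eps\cdot\cost(q)\qquad\text{for all }q\in Q.
\]
\end{definition}
Queries of cost zero impose no condition, and we discard them.

\begin{definition}[Total Sensitivity and Dimension]\label{def:dim}
A query space has \emph{total sensitivity at most $t$ and dimension at most $d$} if there is $m:P\to(0,\infty)$ with $\sum_pm(p)\le t$ such that the functions
\[
g_q(p)=\frac{w(p)f(p,q)}{m(p)\,\cost(q)}
\]
take values in $[0,1]$, and the \emph{ranges} $\{p:g_q(p)>r\}$, for $q\in Q$ and $r\ge0$, have VC dimension at most $d$.
\end{definition}

Two features of this definition need comment. First, the dimension is measured after rescaling by $w/m$, as in~\cite{FSS20}. The statement in~\cite{BFLSZ} refers to the level sets of $f$ itself, but no bound can hold in terms of those. Indeed, let $P=[n]$, $w(i)=4^{-i}$, and $f(i,A)=4^i(1+\mathbf 1[i\in A])$ for $A\subseteq[n]$. The level sets of $f$ form a chain, and the sensitivities sum to at most $2$. Yet a set $S$ with $|S|<n/2$ gives the same estimate for the queries $\emptyset$ and $P\setminus S$, whose costs are $n$ and more than $3n/2$. So $S$ is not a $\frac15$-coreset.

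Second, \cite{BFLSZ,FSS20} also count the trivial level set $P$ (or its complement) as a range. This raises the VC dimension by at most one. Under that convention our upper bound holds as stated, and our lower bound holds with $d-1$ in place of $d$. We also show that for $d\ge2$ and $\eps$ below an absolute constant, the optimal size is $\Theta(\Sz(t,d,\eps))$ when $d$ is the pseudo-dimension of $\{g_q\}$, which involves no such convention.

\begin{definition}[Relative Approximation \cite{HS11}]
Let $\G$ be a class of functions $P\to[0,1]$ and let $t\ge1$. For a probability measure $\mu$ on $P$, put $a_\mu(g)=\max\{\mu g,1/t\}$. A probability measure $\nu$ on $P$ is a \emph{relative $(1/t,\eps)$-approximation} of $\mu$ if $|\nu g-\mu g|\le\eps\,a_\mu(g)$ for all $g\in\G$. It is \emph{unweighted of size $s$} if it is uniform on a multiset of $s$ points.
\end{definition}

\begin{theorem}[\cite{Hau95}]\label{thm:haussler}
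Let $\G$ be a family of sets of VC dimension at most $d$, or a class of $[0,1]$-valued functions of pseudo-dimension at most $d$, where $d\ge1$. For every probability measure $\nu$ and $\delta\in(0,1]$, a subfamily with pairwise $L_1(\nu)$ distances greater than $\delta$ has at most $e(d+1)(2e/\delta)^d\le(30/\delta)^d$ members.
\end{theorem}

\section{Sensitivity Reweighting}\label{sec:upper}
This section proves the first part of Theorem~\ref{thm:main}. We start from the distribution that sensitivity sampling would draw from, and repeatedly move mass so that a constant fraction of its support disappears; see Algorithm~\ref{alg}. Our concern is the size of the output. The procedure works with explicit nets of ranges, so unlike sampling it can take time exponential in $d$.

\begin{algorithm}[!htb]
\caption{\textsc{Reweight}$(\G,\mu,s)$}\label{alg}
\KwIn{A class $\G$, a probability measure $\mu$ on $P$, and a target size $s\ge64$.}
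\KwOut{A probability measure supported on at most $s$ points.}
$\nu\gets\mu$\;
\While{the support of $\nu$ has $n>s$ points}{
Let $I$ be the $\lceil n/2\rceil$ lightest points of the support\;
Obtain $x\in[-1,1]^I$ from Lemma~\ref{lem:partial} with $y=0$\;
Negate $x$ if needed, so that $x_p=-1$ for at least $|I|/4$ points\;
$\nu(p)\gets(1+x_p)\nu(p)$ for all $p\in I$\;}
\Return $\nu$\;
\end{algorithm}

\subsection{Partial Colorings with Relative Error}
\begin{theorem}[\cite{LM15}]\label{thm:lm}
Let $v_1,\dots,v_k\in\REAL^n$ and $y\in[-1,1]^n$, and let $\lambda_1,\dots,\lambda_k\ge0$ satisfy $\sum_ie^{-\lambda_i^2/16}\le n/16$. Then there is $x\in[-1,1]^n$ with at least $n/2$ coordinates in $\{\pm1\}$ such that $|\langle x-y,v_i\rangle|\le\lambda_i\|v_i\|_2$ for all $i$.
\end{theorem}
In~\cite{LM15} the coordinates are arbitrarily close to $\pm1$; the form above follows by compactness.

\begin{definition}[Coverable Class]
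A class $\G$ of functions $P\to[0,1]$ is \emph{$(t,M,d)$-coverable}, where $t,M,d\ge1$, if the following holds for every probability measure $\nu$ on $P$ and every $\delta\in(0,1]$. There is a \emph{net} $\Net\subseteq\G$ of size at most $M\delta^{-d}$ such that every $g\in\G$ has some $h\in\Net$ with $\nu|g-h|\le\delta\,a_\nu(g)$.
\end{definition}
Taking maximal $(\delta/t)$-separated subfamilies shows that the classes in Theorem~\ref{thm:haussler} are $(t,(30t)^d,d)$-coverable.

\begin{lemma}\label{lem:partial}
Let $\G$ be $(t,M,d)$-coverable and let $\nu$ be a probability measure on $P$. Let $I\subseteq P$ consist of $n\ge32$ points, each with $\nu(p)\le2/n$, and let $y\in[-1,1]^I$. Then there is $x\in[-1,1]^I$ with at least $n/2$ coordinates in $\{\pm1\}$ such that $\sum_{p\in I}\nu(p)(x_p-y_p)=0$ and, for all $g\in\G$,
\[
\Big|\sum_{p\in I}\nu(p)(x_p-y_p)g(p)\Big|=O\left(\sqrt{\frac{d\,a_\nu(g)}{n}\,\ln\big(1+(M/n)^{1/d}\big)}\right).
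\]
\end{lemma}
\begin{proof}
Let $R=(64M/n)^{1/d}$, $\bar R=\max\{1,R\}$ and $\delta_j=2^{-j}\min\{1,R\}$. Choose $J$ with $\delta_J^2\le\ln(1+R)/n$. For $0\le j\le J$ take a net $\Net_j$ at scale $\delta_j$, so that $|\Net_j|\le\frac n{64}(2^j\bar R)^d$. For $h\in\Net_j$ with $j\ge1$, let $h^-\in\Net_{j-1}$ be an element that covers $h$. For $j=0$ let $h^-=0$.

To each $h\in\Net_j$ associate the vector $\big(\nu(p)(h-h^-)(p)\big)_{p\in I}$, whose squared norm is at most $\frac2n\nu|h-h^-|$, and the parameter
\[
\lambda_j=4\sqrt{\ln\big(2^j(2^j\bar R)^d\big)}=O\Big(\sqrt{d(j+\ln\bar R)}\Big).
\]
Add the vector $(\nu(p))_{p\in I}$ with parameter $0$. Since
\[
1+\sum_j|\Net_j|e^{-\lambda_j^2/16}\le1+\frac n{32}\le\frac n{16},
\]
Theorem~\ref{thm:lm} gives a point $x$. It remains to bound the error.

Fix $g$ and put $a=a_\nu(g)\le1$. Let $h_J\in\Net_J$ cover $g$, and let $h_{j-1}=h_j^-$. Passing to a covering element at scale $\delta_j$ multiplies $a_\nu$ by at most $1+\delta_j$. Hence $a_\nu(h_j)\le e^2a$ for all $j$. Writing $g=h_0+\sum_{j\ge1}(h_j-h_{j-1})+(g-h_J)$, we bound the error by
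\[
\sqrt{\frac{2e^2a}{n}}\Big(\lambda_0+\sum_{j\ge1}\lambda_j\sqrt{\delta_{j-1}}\Big)+2\delta_Ja
=O\left(\sqrt{\frac{da}{n}\big(\ln\bar R+\min\{1,R\}\big)}\right).
\]
Finally, $\ln\bar R+\min\{1,R\}=O(\ln(1+R))$, and $\ln(1+R)\le64\ln(1+(M/n)^{1/d})$.
\end{proof}

\begin{theorem}\label{thm:cover}
Let $\G$ be $(t,M,d)$-coverable, let $\eps\in(0,1)$, and put $\rho_M=(M\eps^2/t)^{1/(d+1)}$. If
\[
s\ge\frac{Cdt}{\eps^2}\ln(1+\rho_M)
\]
for a large absolute constant $C$, then Algorithm~\ref{alg} returns a relative $(1/t,\eps)$-approximation of $\mu$. For $M=(30t)^d$, the right-hand side is $O(\Sz(t,d,\eps))$.
\end{theorem}
\begin{proof}
Since $\rho_M\ge\eps^2/t$, we have $s\ge C/2\ge64$. Let $\nu_i$ be the measure after $i$ rounds, and let $n_i$ be the size of its support. The points of $I$ have mass at most $2/n_i$, so Lemma~\ref{lem:partial} applies. Each $\nu_{i+1}$ is a probability measure, and $n_{i+1}\le\frac78n_i$.

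Fix $g$ and let $a_i=a_{\nu_i}(g)$. In every round $|I|\ge n_i/2>s/2$ and $a_i\ge1/t$, so
\begin{equation}\label{eq:round}
|\nu_{i+1}g-\nu_ig|\le\eta_ia_i,\qquad\text{where}\quad
\eta_i=O\left(\sqrt{\frac{dt}{n_i}\ln\big(1+(M/s)^{1/d}\big)}\right).
\end{equation}
From $\ln(1+\rho_M)\ge\rho_M/(1+\rho_M)$ we get $M/s\le\rho_M^d(1+\rho_M)$. Hence
\[
\ln\big(1+(M/s)^{1/d}\big)\le\ln(1+\rho_M+\rho_M^2)\le2\ln(1+\rho_M).
\]
Also $\sum_in_i^{-1/2}=O(s^{-1/2})$, where the sum is over the rounds performed. Thus $\sum_i\eta_i\le\eps/2$ for large $C$. By~\eqref{eq:round}, $a_{i+1}\le(1+\eta_i)a_i$, so $a_i\le2a_0$ throughout. The total error is therefore at most $\eps a_0$.

If $M=(30t)^d$, then $\rho_M\le30\rho$, and so $\ln(1+\rho_M)\le30\ln(1+\rho)$.
\end{proof}

\subsection{Unweighted Approximations}
Equal weights require full colorings. Simply iterating Lemma~\ref{lem:partial} would lose an unbounded factor, because a small range can stay uncolored for many rounds. We avoid this by coloring almost all points in a single step. Call a coloring $\chi:Y\to\{\pm1\}$ \emph{balanced} if $\chi(Y)=0$, where $\chi(A)=\sum_{p\in A}\chi(p)$.

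\begin{lemma}\label{lem:full}
Let $d\ge2$, and let $\mathcal R$ be a family of VC dimension at most $d$ on a set $Y$ of even size $n$.
\begin{enumerate}
\item[(a)] Some balanced coloring has $|\chi(A)|=O(\sqrt{d\,n^{1-1/d}})$ for all $A\in\mathcal R$.
\item[(b)] For every $t\ge1$, some balanced coloring has, for all $A\in\mathcal R$,
\[
|\chi(A)|=O\Big(\sqrt{d\max\{|A|,n/t\}\ln(1+tn^{-1/d})}\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Start from $y=0$. While the set $I=\{p:|y_p|<1\}$ has size $k\ge32$, update $y$ on $I$ by Lemma~\ref{lem:partial}, with $t=1$, $M=30^d$, and $\nu$ uniform on $I$. This preserves $\sum_py_p=0$, at least halves $k$, and changes each $\sum_{p\in A}y_p$ by $O(\sqrt{dk^{1-1/d}})$. As $1-1/d\ge1/2$, these changes sum to $O(\sqrt{dn^{1-1/d}})$. At the end, the coordinates outside $I$ sum to an integer that has absolute value at most $k<32$ and the parity of $k$. So the remaining coordinates can be rounded to give a balanced coloring.

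(b) Let $R=tn^{-1/d}$. If $R\le2$, then (a) suffices, since $n^{1-1/d}=Rn/t$. Assume $R>2$. Let $\Net_j$ be a maximal subfamily with pairwise Hamming distances greater than $2^{-j}n/t$, for $j=0,\dots,J$, where $J$ is so large that $\Net_J=\mathcal R$. By Theorem~\ref{thm:haussler}, $|\Net_j|\le n(30\cdot2^jR)^d$. For $h\in\Net_j$ let $v=h-h^-$ be its \emph{link}, where $h^-$ is a nearest element of $\Net_{j-1}$, and $h^-=0$ if $j=0$. Put
\[
\lambda_j^2=4\ln\big(10\cdot2^jR^4(30\cdot2^jR)^d\big)=O\big(d(j+\ln R)\big).
\]

Split $Y$ into pairs, and let $\sigma$ be a uniformly random coloring with opposite signs on each pair. For a nonzero link $v$ at level $j$, let $b_v$ be the integer nearest to $\langle v,\sigma\rangle/(2\sqrt2\lambda_j\|v\|_2)$. Hoeffding's inequality gives $\Pr[b_v=i]\le e^{-i^2\lambda_j^2/2}$ for $i\ne0$. To bound the entropy of $b_v$, use $z\ln(1/z)\le\sqrt z$ for $i\neq0$ and $z\ln(1/z)\le1-z$ for $i=0$. As $\lambda_j\ge2$, the entropy is at most $5e^{-\lambda_j^2/4}$. So the joint entropy of all the $b_v$ is at most $n/R^4$, and they are all constant on some set $\Sigma$ of colorings of probability at least $e^{-n/R^4}$.

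Identify these colorings with points of the cube $\{\pm1\}^{n/2}$. If $z$ is the mean Hamming distance from a random point to $\Sigma$, the bounded differences inequality gives $\Pr[\Sigma]\le e^{-4z^2/n}$. Thus $z\le n/(2R^2)$, and the same holds for $-\Sigma$. Hence some $\sigma,\sigma'\in\Sigma$ agree on at most $n/R^2$ pairs.

The partial coloring $\chi=(\sigma-\sigma')/2$ sums to zero, and $|\langle v,\chi\rangle|\le\sqrt2\lambda_j\|v\|_2$ for each link at level $j$. Every $A\in\mathcal R$ is a sum of links, one per level. The link at level $0$ has $\|v\|_2^2\le|A|+2n/t$, and the link at level $j\ge1$ has $\|v\|_2^2\le2^{1-j}n/t$. Summing gives the bound in (b) for $\chi$.

The number $k$ of uncolored points is even and at most $2n/R^2$. Since $d\ge2$, we have $k^{1-1/d}\le2n^{1-1/d}/R=2n/t$. Coloring these points by (a) adds $O(\sqrt{dn/t})$.
\end{proof}

\begin{theorem}\label{thm:unweighted}
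Consider a family of subsets of $P$ of VC dimension at most $d$, where $d\ge2$. For every integer $s\ge C\cdot\Sz(t,d,\eps)$, every probability measure $\mu$ on $P$ has an unweighted relative $(1/t,\eps)$-approximation of size $s$.
\end{theorem}
\begin{proof}
For large $j$, the uniform measure on some multiset of size $2^js$ is within $\eps/(3t)$ of $\mu$ on every set. Treat the copies of a point as distinct points; this does not increase the VC dimension. Apply Lemma~\ref{lem:full}(b) $j$ times, each time keeping one color class. A step from size $n_i$ changes the measure of $A$ by $|\chi(A)|/n_i$, so~\eqref{eq:round} holds with $M=t^d$, for which $\rho_M=\rho$. The calculation after~\eqref{eq:round}, with $\eps/3$ in place of $\eps$, completes the proof.
\end{proof}

\subsection{Reduction to $\eps$-Coresets}
\begin{theorem}[Theorem~\ref{thm:main}, Part 1, Restated]
Let $(P,w,Q,f)$ and $m$ be as in Definition~\ref{def:dim}, and let $\mu(p)=m(p)/\sum_{p'}m(p')$. There is an $\eps$-coreset $(S,u)$ with $|S|=O(\Sz(t,d,\eps))$. If $d\ge2$, we may take $u(p)=w(p)/(|S|\mu(p))$.
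\end{theorem}
\begin{proof}
Let $t'=\sum_pm(p)\le t$, so that $\mu g_q=1/t'$ for every $q$. Let $\nu$ be a relative $(1/t,\eps/2)$-approximation of $\mu$ for the ranges, from Theorem~\ref{thm:cover} or, if $d\ge2$, from Theorem~\ref{thm:unweighted}. Its size is $O(\Sz(t,d,\eps))$. Since $g_q=\int_0^1\mathbf 1[g_q>r]\,dr$,
\[
|\nu g_q-\mu g_q|\le\frac\eps2\int_0^1\Big(\mu\{g_q>r\}+\frac1t\Big)dr\le\frac{\eps}{t'}.
\]
Give $p$ the total weight $w(p)\nu(p)/\mu(p)$. The resulting estimate of $\cost(q)$ is $t'\cdot\nu g_q\cdot\cost(q)$, which is within a factor $1\pm\eps$ of $\cost(q)$.
\end{proof}
If instead $\{g_q\}$ has pseudo-dimension at most $d$, then Theorem~\ref{thm:cover} applies to this class directly and gives the same size.

\paragraph{Intuition for the Bound.}
A random sample pays a union bound over about $t^d$ essentially different ranges of measure $1/t$, which costs $\log t^d$. A partial coloring of $s$ points pays only $\log(t^d/s)$. When $s$ exceeds $t^d$, all of these ranges can be preserved exactly, and only finer differences between ranges cause any error. The factor $d\ln(1+\rho)$ records both effects.

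\section{Lower Bounds}\label{sec:lower}
In this section the queries are subsets $A\subseteq P$ with loss $f(p,A)=\mathbf 1[p\in A]$, and the letter $q$ denotes a prime. Suppose that $w(A)\ge W$ for every query and $w(P)\le tW$. Then $m=w/W$ has total at most $t$, and $g_A=\frac{W}{w(A)}\mathbf 1_A$. So the ranges are exactly the queries and the empty set.

\subsection{Random Subsets of an Affine Space}
Let $d\ge2$, $U=\F_q^{d-1}\times\F_q$ and $N=q^d$. A \emph{hyperplane} is a set $\{(y,z):z=\langle a,y\rangle+b\}$, where $(a,b)\in\F_q^d$. There are $N$ hyperplanes. Each has $N/q$ points, and any two share at most $N/q^2$ points.

Containing a given point is one nontrivial affine condition on $(a,b)$. Suppose that, for each $i\in[k]$, some hyperplane meets $\{x_1,\dots,x_k\}$ exactly in $\{x_1,\dots,x_i\}$. Then the hyperplanes through $x_1,\dots,x_i$ form a nonempty affine space whose dimension drops with each $i$. Consequently
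\begin{equation}\label{eq:flag}
k\le d,\quad\text{and if $k=d$ then only one hyperplane contains }x_1,\dots,x_k.
\end{equation}
In particular, the hyperplanes have VC dimension at most $d$.

An \emph{$s$-threshold set} is a set of hyperplanes of the form $\{H:\sum_{p\in S\cap H}u(p)\le\theta\}$, where $S\subseteq U$, $|S|\le s$, and $u$ and $\theta$ are real. The key lemma says that, for small $s$, such a set cannot even identify the hyperplanes that contain unusually few input points.

\begin{lemma}\label{lem:key}
There are absolute constants $\gamma\in(0,1)$ and $C_0\ge1$ with the following property. Let $n>0$ be real, put $L=n/q$ and $K=N/n$, and assume that $q$, $L$ and $\ln K$ are at least $C_0$. Let
\[
r=\frac{\min\{L,\ln K\}}{200},\qquad\Delta=\sqrt{Lr}.
\]
Then there is $X\subseteq U$ with $|X|\le2n$ such that no $\lceil\gamma n\rceil$-threshold set $T$ satisfies
\begin{equation}\label{eq:sep}
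\{H:|X\cap H|\le L-2\Delta\}\subseteq T\subseteq\{H:|X\cap H|<L-\Delta\}.
\end{equation}
\end{lemma}

The idea is that the hyperplanes of such a $T$ tend to avoid the points of $X$. Few points of $U$ can be avoided in this way, so $T$ would reveal more about a random $X$ than its short description allows. The difficulty is to show that the effect is shared by a constant fraction of $X$; this is Lemma~\ref{lem:subsets}. Throughout, $C_0$ is sufficiently large, and hence so are $r$, $K$, $q$ and $n$.

Let $D=e^{40r}\le K^{1/5}$. Call a distribution $\nu$ on hyperplanes \emph{spread} if $\nu(H)\le D/N$ for all $H$. For $p\in U$ and $Y\subseteq U$ define
\[
\phi_\nu(p)=\frac1q-\Pr_{H\sim\nu}[p\in H],\qquad
\nu[Y]=\E_{H\sim\nu}|Y\cap H|,\qquad
B_\nu=\Big\{p:\phi_\nu(p)>\frac1{\sqrt{qn}}\Big\}.
\]
For each $Y\subseteq U$ fix a spread distribution $\nu_Y$ that minimizes $\nu[Y]$, and let
\[
\Phi(Y)=\frac{|Y|}q-\nu_Y[Y]=\max_{\nu\text{ spread}}\ \sum_{p\in Y}\phi_\nu(p).
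\]
The uniform distribution is spread, so $0\le\nu_Y[Y]\le|Y|/q$.

\begin{lemma}\label{lem:bessel}
If $\nu$ is spread, then $\sum_{p\in U}\phi_\nu(p)^2\le D/q$. Hence $|B_\nu|\le Dn$.
\end{lemma}
\begin{proof}
Let $H,H'$ be independent with law $\nu$. Expanding the square gives
\[
\sum_{p\in U}\phi_\nu(p)^2=\E|H\cap H'|-\frac N{q^2}\le\Pr[H=H']\cdot\frac Nq\le\frac Dq.\qedhere
\]
\end{proof}

For an integer $1\le s\le n$, let $\V_s$ consist of the distributions $\nu_Z$ with $|Z|\le s$, together with the uniform distributions on the $s$-threshold sets of size at least $N/D$. All of these are spread. There are at most $(eN/s)^s$ subsets of $U$ of size at most $s$. For a fixed such subset, the threshold sets are cut out by halfspaces from $N$ points of $\REAL^s$, so by the Sauer--Shelah lemma they number at most $(eN/s)^{s+1}$. Therefore
\begin{equation}\label{eq:count}
|\V_s|\le(eN/s)^{4s}.
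\end{equation}

\begin{lemma}\label{lem:random}
There is a set $X\subseteq U$ with the following properties.
\begin{enumerate}
\item[(i)] $\big||X|-n\big|\le q\Delta/2$, and in particular $|X|\le2n$.
\item[(ii)] At least $N/D$ hyperplanes $H$ have $|X\cap H|\le L-2\Delta$.
\item[(iii)] $|X\cap B_\nu|\le20s$ for every integer $s\in[nK^{-1/4},n]$ and every $\nu\in\V_s$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each point of $U$ in $X$ independently with probability $1/K$. By the Chernoff bound, (i) fails with probability at most $2e^{-qr/12}$.

For (ii) we use the reverse Chernoff bound of Klein and Young~\cite{KY15}: a binomial variable with mean $L$ and success probability at most $1/2$ is at most $(1-\xi)L$ with probability at least $e^{-9\xi^2L}$, provided that $0<\xi\le1/2$ and $\xi^2L\ge3$. Apply this to $|X\cap H|$ with $\xi=2\Delta/L$. The fraction of hyperplanes with $|X\cap H|\le L-2\Delta$ then has mean at least $\alpha=e^{-36r}$. With probability at least $\alpha/2$, this fraction is at least $\alpha/2\ge1/D$.

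For $s$ as in (iii), \eqref{eq:count} gives $|\V_s|\le K^{8s}$. For each $\nu\in\V_s$, Lemma~\ref{lem:bessel} gives
\[
\Pr\big[|X\cap B_\nu|\ge20s\big]\le\Big(\frac{eDn}{20sK}\Big)^{20s}\le K^{-10s}.
\]
So (iii) fails with probability at most $\sum_{s\ge1}K^{-2s}\le2K^{-2}$. Since $K\ge e^{200r}$ and $q$ is large, $2e^{-qr/12}+2K^{-2}<\alpha/2$. Thus all three properties hold with positive probability.
\end{proof}

Fix such a set $X$, and let $\kappa=10^5$.

\begin{lemma}\label{lem:subsets}
Every $Y\subseteq X$ satisfies $\Phi(Y)\le\kappa\sqrt{r|Y|/q}+\sqrt L$.
\end{lemma}
\begin{proof}
We use induction on $k=|Y|$. Put $\lambda=k/q$ and $\sigma=\sqrt{\lambda r}$. If $k\le n/D$, then Lemma~\ref{lem:bessel} and Cauchy--Schwarz give $\Phi(Y)\le\sqrt{kD/q}\le\sqrt L$. If $\lambda\le\kappa^2r$, then $\Phi(Y)\le\lambda\le\kappa\sigma$. So assume that $k>n/D$ and $\lambda>\kappa^2r$, and let $\theta=\sqrt{r/\lambda}\le1$.

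We first find a small fingerprint $Z\subseteq Y$ such that $\nu_Z$ is nearly optimal for $Y$. Put each point of $Y$ in $Z$ independently with probability $\beta=1/400$, and consider the events
\begin{gather}
|Z|\le k/100,\label{eq:z1}\\
\nu_Y[Z]\le\beta\,\nu_Y[Y]+2\sqrt\lambda,\label{eq:z2}\\
\frac1N\sum_H\exp\Big(\beta(1-e^{-\theta})|Y\cap H|-\theta|Z\cap H|\Big)\le4.\label{eq:z3}
\end{gather}
Each fails with probability at most $1/4$. For~\eqref{eq:z1} this is Markov's inequality. For~\eqref{eq:z2} it is Chebyshev's inequality, since the variance of $\nu_Y[Z]$ is at most $\nu_Y[Y]\le\lambda$. For~\eqref{eq:z3} it is Markov's inequality again: we have $\E e^{-\theta|Z\cap H|}=(1-\beta(1-e^{-\theta}))^{|Y\cap H|}$, so each term has mean at most $1$. Fix $Z$ satisfying all three, and let $\nu=\nu_Z$.

Since $\nu$ is spread, \eqref{eq:z3} and Jensen's inequality give
\[
\beta(1-e^{-\theta})\,\nu[Y]-\theta\,\nu[Z]\le\ln(4D)\le42r.
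\]
The choice of $\nu_Z$ and~\eqref{eq:z2} give $\nu[Z]\le\nu_Y[Z]\le\beta\nu_Y[Y]+2\sigma$. Using $1-e^{-\theta}\ge\theta/(1+\theta)$ and $r/\theta=\theta\lambda=\sigma$, we obtain
\[
\nu[Y]\le(1+\theta)\Big(\nu_Y[Y]+\frac{44\sigma}\beta\Big)\le\nu_Y[Y]+\Big(1+\frac{88}\beta\Big)\sigma.
\]
Equivalently,
\begin{equation}\label{eq:near}
\Phi(Y)\le\sum_{p\in Y}\phi_\nu(p)+35201\,\sigma.
\end{equation}

Now let $s=\lceil k/100\rceil$. Then $\nu\in\V_s$ by~\eqref{eq:z1}, and $nK^{-1/4}\le n/(100D)\le s\le n$. Property (iii) gives $|Y\cap B_\nu|\le20s\le k/4$, as $k\ge400$. By induction, the points of $Y\cap B_\nu$ contribute at most $\kappa\sigma/2+\sqrt L$ to the sum in~\eqref{eq:near}. The other points contribute at most $k/\sqrt{qn}\le\sqrt{2\lambda}\le2\sigma$. Since $35203\le\kappa/2$, the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:key}]
Let $\gamma=1/(640\kappa^2)$ and $s=\lceil\gamma n\rceil$, so that $nK^{-1/4}\le s\le2\gamma n$. Suppose that an $s$-threshold set $T$ satisfies~\eqref{eq:sep}, and let $\nu$ be uniform on $T$. By (ii) we have $\nu\in\V_s$, so (iii) gives $|X\cap B_\nu|\le40\gamma n$. By (i) and~\eqref{eq:sep},
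\[
\sum_{p\in X}\phi_\nu(p)=\frac{|X|}q-\nu[X]\ge\Big(L-\frac\Delta2\Big)-(L-\Delta)=\frac\Delta2.
\]
On the other hand, Lemma~\ref{lem:subsets} gives
\[
\sum_{p\in X}\phi_\nu(p)\le\Phi(X\cap B_\nu)+\frac{2n}{\sqrt{qn}}\le\kappa\sqrt{40\gamma Lr}+3\sqrt L=\frac\Delta4+\frac{3\Delta}{\sqrt r}.
\]
These inequalities contradict each other when $r>144$.
\end{proof}

\subsection{Hard Query Spaces}
For $\eps$ bounded away from zero we use the classical lower bound for $\eps$-nets.

\begin{theorem}[\cite{PW90,KPW92}]\label{thm:nets}
For every sufficiently small $\xi>0$ there is a finite set system of VC dimension at most $2$ in which every set contains at least a $\xi$ fraction of the points, and every hitting set has size $\Omega(\xi^{-1}\log\xi^{-1})$.
\end{theorem}

\begin{theorem}[Theorem~\ref{thm:main}, Part 2, Restated]\label{thm:lower}
For all $t\ge2$, $d\ge1$ and $\eps\in(0,1)$, there is a query space of total sensitivity at most $t$ and dimension at most $d$ in which every $\eps$-coreset, with arbitrary real weights, has $\Omega(\Sz(t,d,\eps))$ points.
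\end{theorem}
\begin{proof}
Let $\eps_0\le1/4$ be a small absolute constant, fixed in Case (i).

\medskip\noindent\textbf{Case (i): $d\ge2$ and $\eps\le\eps_0$.}
Let $C_1=2e^{C_0}$, $\bar\rho=\max\{1,\rho\}$ and $\ell=d\ln(e\bar\rho)$. Choose a prime $q$ and a real $n$ with
\[
\frac{C_1t\bar\rho}{\rho}\le q\le\frac{2C_1t\bar\rho}{\rho},\qquad n=\frac{t^2\ell}{20000\,q\,\eps^2}.
\]
Since $(\rho/\bar\rho)\ln(e\bar\rho)\ge\ln(1+\rho)$, we have $n=\Omega(\Sz(t,d,\eps))$.

We check the hypotheses of Lemma~\ref{lem:key}. Clearly $q\ge C_0t$. From $\ln(e\bar\rho)\le\bar\rho$ we get $n\le dt\rho/\eps^2=d(t/\rho)^d$. Hence
\[
K=\frac{q^d}{n}\ge\frac{(C_1\bar\rho)^d}{d}\ge(e^{C_0}\bar\rho)^d,
\]
and so $\ln K\ge\max\{C_0,\ell\}$. Next, $\rho\ge\eps^{2/3}$ gives $t/(q\eps)\ge\eps^{-1/3}/(2C_1)$. Thus, if $\eps_0$ is small enough,
\[
L=\frac{\ell}{20000}\Big(\frac t{q\eps}\Big)^2\ge C_0\ell.
\]
So the lemma provides a set $X$, and
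\begin{equation}\label{eq:delta}
\Delta\ge\sqrt{\frac{L\ell}{200}}=\frac{\ell t}{2000\,q\eps}=\frac{10\,\eps n}t.
\end{equation}

Let $P=X\cup\{o\}$, where the points of $X$ have weight $1$ and the new point $o$ has weight $W=2n/(t-1)$. For each hyperplane $H$ there is a query $A_H=(X\cap H)\cup\{o\}$. Every query has weight at least $W$, and $w(P)\le tW$. Every nonempty range contains $o$, so a shattered set of two or more points avoids $o$. By~\eqref{eq:flag}, the dimension is at most $d$.

Let $(S,u)$ be an $\eps$-coreset. Its estimate for $A_H$ is a constant plus $\sum_{p\in S\cap H}u(p)$. The estimate is at most $(1+\eps)(W+L-2\Delta)$ if $|X\cap H|\le L-2\Delta$, and at least $(1-\eps)(W+L-\Delta)$ if $|X\cap H|\ge L-\Delta$. The second quantity is strictly larger than the first, because $2\eps(W+L)\le10\eps n/t\le\Delta$ by~\eqref{eq:delta}. So an $|S|$-threshold set satisfies~\eqref{eq:sep}, and therefore $|S|>\gamma n$.

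\medskip\noindent\textbf{Case (ii): $d=1$ and $\eps\le\eps_0$.}
Here $\rho=\eps$ and $\Sz\le t/\eps$. Take a point $o$ of weight $W=1/(4\eps)$, and $\lfloor(t-1)W\rfloor=\Omega(t/\eps)$ further points $p$ of weight $1$. The queries are $\{o\}$ and the pairs $\{o,p\}$, so the dimension is $1$. A coreset that omits $p$ gives the same estimate for $\{o\}$ and $\{o,p\}$. This is impossible, since $(1+\eps)W<(1-\eps)(W+1)$.

\medskip\noindent\textbf{Case (iii): $\eps>\eps_0$.}
We use unit weights. Since $\eps<1$, a coreset must hit every query. If $d=1$ or $t$ is at most an absolute constant, then $\Sz=O(dt)$. In this case take all $d$-subsets of $\lfloor dt\rfloor$ points as queries. A hitting set has at least $\lfloor dt\rfloor-d+1\ge dt/2$ points.

Otherwise $d\ge2$, $t$ is large, and $\Sz=O(dt\log t)$. Take the system of Theorem~\ref{thm:nets} with $\xi=2/t$. Any three points are missed by some set, so adding the empty set keeps the VC dimension at most $2$. Form $k=\lfloor d/2\rfloor$ disjoint copies of the system. A query chooses $\lceil k/2\rceil$ of the copies, and is the union of one nonempty set from each. It contains at least a $1/t$ fraction of the points. A shattered set has at most two points in each copy, so the dimension is at most $2k\le d$. A set that hits every query must be a hitting set in more than $k/2$ copies, so it has $\Omega(dt\log t)$ points.
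\end{proof}

\paragraph{Pseudo-dimension.}
In Case (i), the functions $g_{A_H}$ also have pseudo-dimension at most $d$. Suppose that the tests $g(x_i)\ge r_i$, with $0<r_1\le\dots\le r_{d+1}$, realize all $2^{d+1}$ patterns. Each $g_{A_H}$ is a multiple of an indicator, so when the last test holds, the $i$th test holds exactly when $x_i\in A_H$. Thus the queries that contain $x_{d+1}$ shatter $x_1,\dots,x_d$, and none of these $d$ points is $o$. If $x_{d+1}\ne o$, this contradicts the first part of~\eqref{eq:flag}. If $x_{d+1}=o$, then only one hyperplane contains $x_1,\dots,x_d$, while two patterns require such a hyperplane.

\section{Applications}\label{sec:app}
We begin with approximations of range spaces. Recall that an $\eps$-approximation preserves the measure of every range up to an additive error of $\eps$.

\begin{theorem}\label{thm:rel}
Let $d\ge2$, and consider the worst case over all finite range spaces of VC dimension at most $d$ and all probability measures on them. The smallest relative $(p,\eps)$-approximation has size $\Theta(\Sz(1/p,d,\eps))$ for $0<p\le1/2$ and $0<\eps<1$. The smallest $\eps$-approximation has size $\Theta(d\,\eps^{-2d/(d+1)})$ for $0<\eps\le1/4$. Both statements hold with or without weights.
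\end{theorem}
\begin{proof}
The upper bounds are Theorem~\ref{thm:unweighted} with $t=1/p$ and with $t=1$. In the instances of Theorem~\ref{thm:lower}, every query has measure at least $1/t$ under $w/w(P)$. So a relative $(1/t,\eps)$-approximation yields an $\eps$-coreset, which proves the first lower bound. The second follows because an $\eps$-approximation is a relative $(1/2,2\eps)$-approximation.
\end{proof}

Next we determine the dependence on $d$ in Matou\v{s}ek's discrepancy bound~\cite{Mat95}.

\begin{theorem}\label{thm:disc}
For $2\le d\le n$, the largest discrepancy of a set system of VC dimension at most $d$ on $n$ points is $\Theta(\sqrt d\,n^{1/2-1/(2d)})$.
\end{theorem}
\begin{proof}
Call this quantity $h$. It also bounds the discrepancy of such systems on fewer than $n$ points. The upper bound is Lemma~\ref{lem:full}(a). Let $C'$ be a large constant. If $n\le C'd$, the system of all subsets of $d$ points gives $h\ge d/2$, which suffices.

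If $n>C'd$, take a prime $q\in[C_1n^{1/d},2C_1n^{1/d}]$ with $C_1=2e^{C_0}$, and apply Lemma~\ref{lem:key} with $n/2$ in place of $n$. Here $\ln K\ge C_0d$ and $L\ge n^{1-1/d}/(4C_1)\ge C_0d$, so $\Delta=\Omega(\sqrt{dn^{1-1/d}})$. Starting from $X$, color optimally and keep the smaller color class, $j=\lceil\log_2(2/\gamma)\rceil$ times. The resulting set $S$ has at most $\gamma n/2$ points, and $\big|2^j|S\cap H|-|X\cap H|\big|\le2^jh$ for all $H$. If $2^jh<\Delta/2$, then $\{H:2^j|S\cap H|\le L-3\Delta/2\}$ satisfies~\eqref{eq:sep}, a contradiction. Hence $h=\Omega(\Delta)$.
\end{proof}

Finally, range spaces with few small ranges avoid the factor $\log t$ for every $\eps$. Fix $d\ge2$, and call a range space \emph{$d$-shallow} if, on any $n$ points and for any $k\geq 1$, it induces $O(nk^{d-1})$ sets of size at most $k$. Halfplanes are $2$-shallow, and both disks in the plane and halfspaces in $\REAL^3$ are $3$-shallow~\cite{CS89}. From here on, implied constants may depend on $d$ and on the constant in this definition.

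\begin{theorem}[\cite{DEG16}]\label{thm:deg}
In a $d$-shallow range space on $n$ points, a family of ranges of size at most $k$ with pairwise Hamming distances greater than $h$, where $1\le h\le k\le n$, has $O(nk^{d-1}/h^d)$ members.
\end{theorem}

\begin{theorem}\label{thm:shallow}
Every probability measure on a finite $d$-shallow range space has a weighted relative $(p,\eps)$-approximation of size $O(p^{-1}\eps^{-2d/(d+1)})$. Consequently, a query space of total sensitivity at most $t$ whose ranges are $d$-shallow has an $\eps$-coreset of size $O(t\,\eps^{-2d/(d+1)})$.
\end{theorem}
\begin{proof}
Let $t=1/p$. Replicating points preserves shallowness, so Theorem~\ref{thm:deg} extends to any probability measure $\nu$ by rational approximation. It shows that the ranges of measure at most $a$ can be covered to within $\delta a/2$ by $O(a^{-1}\delta^{-d})$ ranges. Take the union of these covers over the distinct values $a=\min\{1,2^i/t\}$, $i\ge0$. This shows that the ranges are $(t,O(t),d)$-coverable. Theorem~\ref{thm:cover} now applies with $\rho_M=O(\eps^{2/(d+1)})$. The reduction at the end of Section~\ref{sec:upper} gives the coreset.
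\end{proof}

\begin{thebibliography}{DIKMO26}\small
\bibitem[Ale90]{Ale90} R.~Alexander. Geometric methods in the study of irregularities of distribution. \emph{Combinatorica}, 10, 1990.
\bibitem[BFLSZ16]{BFLSZ} V.~Braverman, D.~Feldman, H.~Lang, A.~Statman, and S.~Zhou. New frameworks for offline and streaming coreset constructions. arXiv:1612.00889.
\bibitem[BS18]{BS18} J.~Balogh and J.~Solymosi. On the number of points in general position in the plane. \emph{Discrete Analysis}, 2018.
\bibitem[CS89]{CS89} K.~Clarkson and P.~Shor. Applications of random sampling in computational geometry, II. \emph{Discrete Comput. Geom.}, 4, 1989.
\bibitem[DEG16]{DEG16} K.~Dutta, E.~Ezra, and A.~Ghosh. Two proofs for shallow packings. \emph{Discrete Comput. Geom.}, 56, 2016. See also arXiv:1412.5215.
\bibitem[DIKMO26]{DIKMO26} Z.~Ding, K.~Ickstadt, N.~Klein, A.~Munteanu, and S.~Omlor. Scalable learning of multivariate distributions via coresets. arXiv:2603.19792.
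\bibitem[Ezr16]{Ezr16} E.~Ezra. A size-sensitive discrepancy bound for set systems of bounded primal shatter dimension. \emph{SIAM J. Comput.}, 45, 2016.
\bibitem[FL11]{FL11} D.~Feldman and M.~Langberg. A unified framework for approximating and clustering data. In \emph{STOC}, 2011.
\bibitem[FSS20]{FSS20} D.~Feldman, M.~Schmidt, and C.~Sohler. Turning big data into tiny data: Constant-size coresets for $k$-means, PCA, and projective clustering. \emph{SIAM J. Comput.}, 49, 2020.
\bibitem[Hau95]{Hau95} D.~Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{J. Combin. Theory Ser. A}, 69, 1995.
\bibitem[HS11]{HS11} S.~Har-Peled and M.~Sharir. Relative $(p,\eps)$-approximations in geometry. \emph{Discrete Comput. Geom.}, 45, 2011.
\bibitem[KPW92]{KPW92} J.~Koml\'os, J.~Pach, and G.~Woeginger. Almost tight bounds for $\eps$-nets. \emph{Discrete Comput. Geom.}, 7, 1992.
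\bibitem[KW82]{KW82} D.~Kleitman and K.~Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.}, 41, 1982.
\bibitem[KY15]{KY15} P.~Klein and N.~Young. On the number of iterations for Dantzig--Wolfe optimization and packing-covering approximation algorithms. \emph{SIAM J. Comput.}, 44, 2015.
\bibitem[LLS01]{LLS01} Y.~Li, P.~Long, and A.~Srinivasan. Improved bounds on the sample complexity of learning. \emph{J. Comput. Syst. Sci.}, 62, 2001.
\bibitem[LM15]{LM15} S.~Lovett and R.~Meka. Constructive discrepancy minimization by walking on the edges. \emph{SIAM J. Comput.}, 44, 2015.
\bibitem[LS10]{LS10} M.~Langberg and L.~Schulman. Universal $\eps$-approximators for integrals. In \emph{SODA}, 2010.
\bibitem[Mat95]{Mat95} J.~Matou\v{s}ek. Tight upper bounds for the discrepancy of half-spaces. \emph{Discrete Comput. Geom.}, 13, 1995.
\bibitem[MWW93]{MWW93} J.~Matou\v{s}ek, E.~Welzl, and L.~Wernisch. Discrepancy and approximations for bounded VC-dimension. \emph{Combinatorica}, 13, 1993.
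\bibitem[PW90]{PW90} J.~Pach and G.~Woeginger. Some new bounds for epsilon-nets. In \emph{SoCG}, 1990.
\bibitem[RR20]{RR20} V.~Reis and T.~Rothvoss. Linear size sparsifier and the geometry of the operator norm ball. In \emph{SODA}, 2020.
\bibitem[Spe85]{Spe85} J.~Spencer. Six standard deviations suffice. \emph{Trans. Amer. Math. Soc.}, 289, 1985.
\end{thebibliography}
\end{document}
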